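\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cw}{\mathrm{cw}}
\newcommand{\col}[1]{\mathsf{#1}}

\title{Symbolic maps of tree-like networks and the complexity of clique-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{symbolic map} $d$ on a finite set $X$ assigns to each pair of elements a symbol from a set $M$, or the extra value $\odot$. A labelled network with leaf set $X$ \emph{explains} $d$ if $d$ records the labels of least common ancestors, with $\odot$ standing for no common ancestor. Huber, Moulton and Scholz characterized the maps explained by networks whose underlying graph is a tree. We show that, for finite $M$, a family of maps is explained by networks of bounded treewidth if and only if it has bounded clique-width and the graphs formed by the pairs with $d\neq\odot$ exclude some complete bipartite graph as an induced subgraph. This leads to the long-standing question of whether clique-width at most $k$ can be recognized in polynomial time for each fixed $k$, as it can for $k\le 3$. Our main result is that it cannot, unless $\mathrm{P}=\mathrm{NP}$: for every fixed $k\ge 122$, it is NP-complete to decide whether a graph has clique-width at most $k$.
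\end{abstract}

\section{Introduction}

Let $X$ and $M$ be finite non-empty sets, and put $M^\odot=M\cup\{\odot\}$, where $\odot\notin M$. A \emph{symbolic map} is a map $d:\binom X2\to M^\odot$. Its graph $G_d$ has vertex set $X$, and $x,y$ are adjacent if $d(x,y)\ne\odot$. When $|M|=1$ we identify $d$ with $G_d$, so graphs are special symbolic maps. In phylogenetics, $d(x,y)$ is the kind of event at which the lineages of $x$ and $y$ diverged, and one asks whether $d$ can be read off from the least common ancestors in a simple labelled network.

For rooted trees, the maps obtained in this way are the \emph{symbolic ultrametrics} \cite{BD,Gu}. Huber, Moulton and Scholz \cite{HMS} allowed several roots and treated \emph{arboreal} networks, whose underlying graph is a tree. They proved that such a network explains $d$ precisely if $G_d$ is connected and Ptolemaic and $d$ satisfies three conditions on at most four points. They deduced a polynomial-time recognition algorithm, and asked how far their results extend to other networks. Every map that avoids $\odot$ is explained by some single-rooted network \cite{BSH}, and characterizations are known for galled trees \cite{LSH} and, with two symbols, for single-rooted level-1 networks \cite{LSWH}.

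Arboreal networks have treewidth one, and networks of bounded level have bounded treewidth (see e.g.\ \cite{IJW,MVE}). We first determine what networks of bounded treewidth can explain. By Theorem~\ref{thm-net}, a family of symbolic maps is explained by such networks if and only if it has bounded \emph{clique-width} and, for some $s$, none of its graphs $G_d$ contains an induced $K_{s,s}$. Both conditions are visible in the arboreal case, since a Ptolemaic graph has clique-width at most three \cite{GR} and has no induced $K_{2,2}$. The theorem is also an analogue of a result of Gurski and Wanke \cite{GW}, who showed that graphs of bounded clique-width with no $K_{s,s}$ subgraph have bounded treewidth.

Clique-width is therefore the parameter that governs tree-like explanations, and it is natural to ask whether its levels can be recognized efficiently, as arboreal maps can. For graphs this is an old problem. Clique-width goes back to \cite{CER,CO}, and the graphs of clique-width at most two are the cographs. In 2000, Corneil, Habib, Lanlignel, Reed and Rotics \cite{CHLRR} gave a polynomial-time algorithm for clique-width at most three. Fellows, Rosamond, Rotics and Szeider \cite{FRRS} proved that deciding $\cw(G)\le k$ is NP-complete when $k$ is part of the input. For fixed $k$, the problem can be solved in linear time on graphs of bounded treewidth \cite{EGW}, and Oum and Seymour \cite{OS} showed how to distinguish $\cw(G)\le k$ from $\cw(G)\geq 2^{3k+2}$ in polynomial time. To our knowledge, the exact problem has remained open for every fixed $k\ge4$; see \cite{FRRS} and the survey \cite{DJP}. Our main result (Theorem~\ref{thm-main}) is the following.
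\begin{quote}
\emph{For every fixed $k\ge122$, it is NP-complete to decide whether a graph has clique-width at most $k$.}
\end{quote}
Hardness at a fixed value was known for twin-width \cite{BBD1} and mim-width \cite{BBD2}. In contrast, rank-width, which is bounded on the same graph classes as clique-width, can be tested in polynomial time for each fixed value \cite{OS2}.

Section~\ref{sec-prel} fixes terminology, and Section~\ref{sec-der} describes clique-width in terms of partitions. In Section~\ref{sec-net} we prove the characterization for networks. The three sections after it contain the proof of the main result, and do not depend on Section~\ref{sec-net}. We build a graph from a packing problem in Section~\ref{sec-con}, and verify the two directions of the reduction in Sections~\ref{sec-up} and~\ref{sec-low}. Section~\ref{sec-disc} gives an algorithmic corollary and some open problems.

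\section{Preliminaries}\label{sec-prel}

Graphs are finite and simple, and $[k]=\{1,\dots,k\}$. A single vertex counts as a clique. Two disjoint vertex sets are \emph{complete} to each other if all edges between them are present.

A \emph{labelled network} on $X$ is an acyclic digraph $N$ whose set of vertices of outdegree $0$ is $X$, and whose other vertices carry labels from $M$. A vertex $u$ is an \emph{ancestor} of $v$ if there is a directed path, possibly trivial, from $u$ to $v$. A common ancestor of $x,y\in X$ is \emph{least} if none of its children is a common ancestor of $x$ and $y$. We say that $N$ \emph{explains} $d$ if the following holds for all distinct $x,y\in X$: if they have no common ancestor then $d(x,y)=\odot$, and otherwise every least common ancestor has label $d(x,y)$. Least common ancestors are unique in arboreal networks \cite[Proposition 7.1]{HMS}, so this extends the definition in \cite{HMS}. The \emph{treewidth} of $N$ is that of its underlying graph.

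Unlike \cite{HMS}, we allow disconnected networks. We also omit the degree conditions imposed there. These can be restored in each non-trivial component by deleting roots of outdegree one, suppressing vertices of indegree and outdegree one, and moving each leaf with several parents to the end of a new pendant arc. This preserves the map and does not increase the treewidth.

For $A\subseteq X$, call $x,x'\in A$ equivalent if $d(x,y)=d(x',y)$ for all $y\in X-A$. The equivalence classes are the \emph{classes of $A$}. If $A\subseteq A'$, then each class of $A$ lies in a class of $A'$. If $A$ and $B$ are disjoint, then $d$ is constant on the product of a class of $A$ and a class of $B$. In a rooted tree with leaf set $X$, the set $C(v)$ of leaves below a node $v$ is its \emph{cluster}.

A \emph{$k$-expression} builds a symbolic map, whose elements carry labels from $[k]$, by four operations:
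\begin{itemize}
\item create a single labelled element;
\item take the disjoint union of two maps, with value $\odot$ on the new pairs;
\item change every label $i$ to $j$;
\item for $i\ne j$ and $m\in M$, give the value $m$ to all pairs with labels $i$ and $j$, provided that each of them currently has value $\odot$ or $m$.
\end{itemize}
The \emph{clique-width} $\cw(d)$ is the least $k$ for which some $k$-expression builds $d$. For graphs this is the usual definition \cite{CO}.

\section{Characterizing clique-width}\label{sec-der}

In this section we replace expressions by nested partitions. Descriptions of this kind are due to Heule and Szeider \cite{HS} and to Courcelle et al.\ \cite{CHMPR}. We prove the version that we need.

A \emph{$k$-derivation} of $d$ is a rooted binary tree with leaf set $X$, together with a partition $\mathcal P_v$ of each cluster $C(v)$ into at most $k$ \emph{blocks}, such that the following hold.
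\begin{itemize}
\item[(D1)] If $u$ is a child of $v$, then each block of $\mathcal P_u$ lies in a block of $\mathcal P_v$.
\item[(D2)] If $x$ and $y$ lie below different children of $v$ and $d(x,y)\ne\odot$, then they lie in distinct blocks of $\mathcal P_v$, and $d$ is constant on the product of these blocks.
\end{itemize}
For a graph, the conclusion of (D2) is that the two blocks are complete to each other. Every derivation also has the following property.
\begin{itemize}
\item[(D3)] If $x,x'$ lie in one block of $\mathcal P_v$ and $y\notin C(v)$, then $d(x,y)=d(x',y)$.
\end{itemize}
Indeed, $x$ and $x'$ still share a block at the lowest node above both $v$ and $y$. We can apply (D2) there unless both values are $\odot$.

\begin{lemma}\label{lm-der}
A symbolic map $d$ has a $k$-derivation if and only if $\cw(d)\le k$.
\end{lemma}

\begin{proof}
The unions in a $k$-expression form a rooted binary tree. Let $\mathcal P_v$ be the partition by labels just after the union $v$. Equal labels stay equal, which gives (D1). A pair $x,y$ as in (D2) receives its value $m$ from a later operation on two labels $i\neq j$. At that moment the block of $x$ carries one of these labels and the block of $y$ carries the other. So $d$ equals $m$ on their product.

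Conversely, take a $k$-derivation. We show by induction that, for each map $\varphi:\mathcal P_v\to[k]$, some $k$-expression builds the restriction of $d$ to $C(v)$ with the labels given by $\varphi$. This is clear for a leaf. If $\varphi$ is injective, use (D1) and induction to build the two children with these labels, take their union, and apply the fourth operation to each pair of blocks arising in (D2). For general $\varphi$, start from an injective map that agrees with $\varphi$ on one block in each non-empty fibre, and then relabel the other blocks.
\end{proof}

\begin{lemma}\label{lm-classes}
In a $k$-derivation, each cluster has at most $k$ classes and its complement has at most $(|M|+1)^k$ classes. Conversely, if all clusters of some rooted binary tree with leaf set $X$ have at most $p$ classes, then $\cw(d)\le2p$.
\end{lemma}

\begin{proof}
The first statement follows from (D3). For the second, let $\mathcal P_v$ consist of the classes of the clusters of the two children of $v$.
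\end{proof}

\section{Networks of bounded treewidth}\label{sec-net}

We now relate networks to clique-width, starting with the necessary conditions.

\begin{proposition}\label{pr-nec}
Suppose that $d$ is explained by a network $N$ of treewidth at most $k$. Then $\cw(d)$ is bounded in terms of $k$ and $|M|$, and $G_d$ has no induced $K_{s,s}$ for $s=3k+4$.
\end{proposition}

\begin{proof}
Take a binary tree decomposition of $N$ in which each $x\in X$ is assigned its own leaf bag, and restrict the tree to these leaves. We obtain a rooted binary tree with leaf set $X$ and the following property. For each cluster $A$ we can write $V(N)=V_1\cup V_2$ so that $A\subseteq V_1$, $X-A\subseteq V_2$, the set $W=V_1\cap V_2$ has size at most $k+1$, and no arc joins $V_1-W$ and $V_2-W$.

Fix $A$, and let $W(x)$ be the set of ancestors of $x$ in $W$. For $x\in A$ and $U\subseteq W$, let $Z(x,U)$ be the set of vertices in $V_1$ that are ancestors of $x$ and of some element of $U$. Call a vertex of $Z(x,U)$ \emph{low} if it has no child in $Z(x,U)$. The \emph{profile} of $x$ records $W(x)$ and, for each $U$, the set of low vertices in $W$ and the set of labels of the low vertices outside $W$. The number of profiles is bounded in terms of $k$ and $|M|$.

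Let $y\in X-A$. The common ancestors of $x$ and $y$ in $V_1$ form the set $Z(x,W(y))$, and those in $V_2$ are determined by $y$ and $W(x)$. Hence $y$ and the profile of $x$ determine the least common ancestors in $V_2$ and the labels of those in $V_1-W$. They therefore determine $d(x,y)$. So $A$ has boundedly many classes, and Lemma~\ref{lm-classes} applies.

Now suppose that $I$ and $J$ are the parts of an induced $K_{s,s}$. Some cluster $A$ contains between $s/3$ and $2s/3$ elements of $I$, so both $A$ and $X-A$ contain at least $k+2$ of them. A vertex of $W$ is an ancestor of at most one element of $I$ and at most one element of $J$. We can thus choose $y\in J$, and then $x\in I$, so that $W(x)=W(y)=\emptyset$ and exactly one of $x,y$ lies in $A$. But one of the paths from a common ancestor to $x$ and to $y$ must meet $W$, a contradiction.
\end{proof}

For the converse we use a theorem of Dvo\v r\'ak and Kr\'al' \cite{DK}: the chromatic number of a graph is bounded by a function of its clique number and its rank-width. As rank-width is at most clique-width \cite{OS}, the same holds with clique-width in its place.

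\begin{proposition}\label{pr-suf}
Suppose that $\cw(d)\le k$ and that $G_d$ has no induced $K_{s,s}$, where $s\geq 2$. Then $d$ is explained by a network whose treewidth is bounded in terms of $k$, $s$ and $|M|$.
\end{proposition}

\begin{proof}
We may assume that $|X|\ge3$. Let $T$ be the tree of a $k$-derivation with its root suppressed. A \emph{side} is the set of elements of $X$ in one component of $T-e$, for an edge $e$. Each internal node of $T$ divides $X$ into three sides. By Lemma~\ref{lm-classes}, every side has at most $p=(|M|+1)^k$ classes, and the complement of $G_d$ has clique-width at most $2k$.

Call $C\subseteq X$ \emph{narrow} if it contains no independent set of $G_d$ of size $s$. By \cite{DK}, there is $\theta=\theta(k,s)$ such that every narrow set $C$ has a map $C\to[\theta]$ whose non-empty fibres are cliques of $G_d$. Fix a linear order on $X$, and let $\gamma_C$ be the lexicographically first such map.

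Let $A$ be a side, and let $\mathcal N_A$ be the set of narrow classes of all sides $A'\supseteq A$. We divide each narrow class of $A$ into \emph{hubs}: two of its elements lie in the same hub if $\gamma_C$ agrees on them for every $C\in\mathcal N_A$ that contains the class. Each hub is a clique. Moreover, if $A\subseteq A'$ are sides, then $\mathcal N_{A'}\subseteq\mathcal N_A$, and subsets of narrow sets are narrow. Hence
\begin{equation}\label{eq-hub}
\text{every hub of $A'$ meets $A$ in a union of hubs of $A$.}
\end{equation}

We claim that $A$ has at most $h=p\,\theta^{2^{p\theta}}$ hubs. For $C\in\mathcal N_A$, the set $C\cap A$ is a union of classes of $A$. Let the \emph{pattern} of $C$ be the map sending each class $Q$ of $A$ to $\gamma_C(Q\cap C)$. There are at most $2^{p\theta}$ patterns, so it suffices to show that the pattern determines $\gamma_C$ on $C\cap A$. Suppose that $C$ and $C'$ have the same pattern. Then $C\cap A=C'\cap A$. Replace $\gamma_C$ by $\gamma_{C'}$ on this set. If $x\in C\cap A$ and $y\in C-A$ now have equal values, then $\gamma_C(x')=\gamma_C(y)$ for some $x'$ in the class of $x$, and so $d(x,y)=d(x',y)\ne\odot$. Thus the fibres are still cliques. By minimality, $\gamma_C$ is lexicographically at most $\gamma_{C'}$ on $C\cap A$. The claim follows by symmetry.

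A \emph{hub at} an internal node $v$ is a hub of one of its three sides. Let $N$ have as vertices the elements of $X$ and all pairs $(v,K)$, where $K$ is a non-empty clique of $G_d$ that is a union of hubs at $v$. Its arcs are
\begin{itemize}
\item $(v,K)\to(v,K')$, whenever $K'\subsetneq K$;
\item $(v,K)\to(u,K)$, whenever $u$ is an internal neighbour of $v$ and $K$ lies in the side at $v$ in the direction of $u$;
\item $(v,\{x\})\to x$, whenever the leaf $x$ is a neighbour of $v$.
\end{itemize}
In the second case $(u,K)$ is a vertex by \eqref{eq-hub}. A directed cycle would have constant $K$ and would traverse an edge of $T$ in both directions, which is impossible. Induction on the distance from $v$ to a leaf shows that the leaves below $(v,K)$ are exactly the elements of $K$. We obtain a tree decomposition of $N$ by placing in the bag of $v$ its neighbouring leaves and all pairs $(u,K)$ with $u$ equal or adjacent to $v$. Each bag has size at most $4\cdot2^{3h}$.

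If $K$ is the union of two hubs $H,H'$ from different sides at $v$, label $(v,K)$ by the constant value of $d$ on $H\times H'$. Label the other pairs arbitrarily. Let $(v,K)$ be a least common ancestor of $x$ and $y$. If both lay in one side $A$ at $v$, then $(v,K\cap A)$ or some $(u,K)$ would be a child above both. So they lie in different sides, and $K$ is the union of their two hubs. The label is thus $d(x,y)$. Also, non-adjacent elements have no common ancestor.

It remains to find a common ancestor for adjacent $x$ and $y$. Let $e_0,\dots,e_\ell$ be the edges on the path from $x$ to $y$ in $T$, and let $A_i\ni x$ and $B_i\ni y$ be the sides of $e_i$. The class of $x$ in $A_i$ is complete to the class of $y$ in $B_i$. As there is no induced $K_{s,s}$, one of them is narrow. Choose $i<\ell$ maximal such that the class of $x$ in $A_i$ is narrow; this holds for $i=0$. Then the class of $y$ in $B_{i+1}$ is narrow, either by maximality or because $B_\ell=\{y\}$. So $x$ and $y$ lie in hubs at the node between $e_i$ and $e_{i+1}$. The union of these hubs is a clique, as required.
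\end{proof}

Together, the two propositions give the characterization.

\begin{theorem}\label{thm-net}
Let $M$ be finite and let $\mathcal D$ be a family of symbolic maps with values in $M^\odot$. The following are equivalent.
\begin{itemize}
\item[(i)] For some $k$, every $d\in\mathcal D$ is explained by a network of treewidth at most $k$.
\item[(ii)] For some $k$ and $s$, every $d\in\mathcal D$ has $\cw(d)\le k$ and no induced $K_{s,s}$ in $G_d$.
\end{itemize}
\end{theorem}

If $d$ avoids $\odot$, we may also require a single root and unique least common ancestors, as in \cite{LSH,LSWH}. To see this, keep $T$ rooted, use as hubs at $v$ the classes of the clusters of its two children, and define $N$ as above. Every common ancestor of $x$ and $y$ is then an ancestor of $(v,H\cup H')$, where $v$ is their least common ancestor in $T$ and $H,H'$ are their hubs at $v$.

\section{The graph of a packing instance}\label{sec-con}

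From now on we consider graphs. Fix $k\ge122$ and put $r=k-7$. A \emph{packing instance} consists of positive integers $q$, $L$ and $\ell_1,\dots,\ell_p$, written in unary, with all $\ell_s\ge2$ and $\sum_s\ell_s=qL$. We put $n=qL$ and call the indices $s\in[p]$ \emph{items}. The instance is \emph{solvable} if the items can be divided into $q$ groups, in each of which the numbers $\ell_s$ sum to $L$. Deciding this is NP-complete, as it contains \textsc{3-Partition} \cite{GJ}.

The graph that we construct will force a derivation to add vertices along one path of its tree while $r$ blocks stay occupied, so that only seven are spare. Each item becomes a path with $\ell_s$ edges, and completing one of these edges takes six spare blocks. A further part of the graph, the \emph{clock}, holds at least two spare blocks while it is at rest. However, it can make $n$ special moves in which all but one of its spare blocks are shared with an item. Each edge therefore uses up one such move. After every $L$ moves the clock needs all seven spare blocks, and so no item can be in progress. Packing paths between barriers is a classical device, used for bandwidth in \cite{GGJK}.

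We use $r$ \emph{colours}, which include the sixteen colours
\[
\col Y,\ \col K_1,\ \col K_2,\ \col C_1,\ \col C_2,\ \col E_0,\ \col E_1,\ \col E_2,\ \col P_1,\dots,\col P_5,\ \col U,\ \col G,\ \col D .
\]
Every vertex $x$ receives a colour $\kappa(x)$ and a set $\pi(x)$ of colours, called its \emph{view}.

\medskip\noindent\textbf{The graph $\Gamma$.}
The vertices of $\Gamma$ are divided into \emph{bundles}. The \emph{clock bundles} are, in order, $R_0,T_1,R_1,\dots,T_n,R_n$. The \emph{item bundles} are $I_{s,h}$, for $s\in[p]$ and $0\le h\le\ell_s$. They contain the following vertices, where $i\in\{1,2\}$.
\[
\begin{array}{c|c|c|c}
\text{vertex}&\text{bundle}&\text{colour}&\text{view}\\\hline
y_j&T_j&\col Y&\{\col K_1,\col K_2,\col C_1,\col C_2\}\\
b_j^i&T_j&\col K_i&\{\col Y\}\\
w_j^i&R_j\ (j\ge1)&\col K_i&\{\col Y\}\\
z_j^i&R_j\ (j\ge1)&\col K_i&\emptyset\\
c_j^i&R_j\ (j<n)&\col C_i&\{\col Y\}\\
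e_{s,h}&I_{s,h}&\col E_{h\bmod 3}&\{\col U\}\\
f_{s,h}^i&I_{s,h}&\col K_i&\{\col Y\}\\
g_{s,h}^i&I_{s,h}&\col C_i&\{\col Y\}
\end{array}
\]
In addition, each $R_j$ contains some \emph{pads}, with the distinct colours $\col P_1,\col P_2,\dots$. There are five pads in $R_0$ and four in $R_n$, and these have view $\{\col E_0,\col E_1,\col E_2\}$. For $0<j<n$, there are two pads in $R_j$ if $L$ divides $j$ and one otherwise, and these have view $\{\col U\}$. We call the vertices $e_{s,h}$ \emph{links}. The edges of $\Gamma$ are as follows.
\begin{itemize}
\item The vertex $y_j$ is adjacent to all vertices of colour $\col K_1,\col K_2,\col C_1$ or $\col C_2$, except for $b_j^i$, $w_j^i$, $c_{j-1}^i$ and the vertices $z_h^i$ with $h>j$ (for $i=1,2$).
\item For each item $s$, the links $e_{s,0},\dots,e_{s,\ell_s}$ form a path. Its edges are called \emph{item edges}.
\item Every pad of $R_n$ is adjacent to every link.
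\end{itemize}

For distinct vertices $x$ and $y$, we say that $x$ \emph{waits for} $y$ if exactly one of the statements ``$x$ is adjacent to $y$'' and ``$\kappa(x)\in\pi(y)$'' holds. Comparing the edges with the views gives the following complete list of such pairs in $\Gamma$.
\begin{itemize}
\item[(W1)] $y_j$ waits for $b_j^i$, $w_j^i$ and $c_{j-1}^i$, and each of these waits for $y_j$.
\item[(W2)] $y_j$ waits for $z_h^i$ if $h\le j$, and $z_h^i$ waits for $y_j$ if $h>j$.
\item[(W3)] The two ends of an item edge wait for each other.
\item[(W4)] Every link waits for the pads of $R_0$, and the pads of $R_n$ wait for every link.
\end{itemize}

\medskip\noindent\textbf{The graph $\Gamma^*$.}
Replace each vertex of $\Gamma$ by $15$ pairwise non-adjacent \emph{copies}, which inherit its colour, view and bundle. Copies of distinct vertices are adjacent precisely if those vertices are. Then, for any two distinct copies in the same bundle, add to that bundle a \emph{glue vertex} adjacent to just these two. Glue vertices have colour $\col G$ and empty view.

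\medskip\noindent\textbf{The graph $H$.}
Add the following \emph{anchors} to $\Gamma^*$, one at a time:
\begin{itemize}
\item for each colour $\alpha$, a \emph{detector} $\delta_\alpha$ with colour $\col D$ and view $\{\alpha\}$;
\item seven vertices of colour $\col D$, whose views are distinct $2$-element sets not containing $\col D$;
\item for each colour $\alpha$, a \emph{core} $o_\alpha$ with colour $\alpha$ and empty view.
\end{itemize}
When an anchor $y$ is added, join it to each existing vertex $x$ with $\kappa(x)\in\pi(y)$. The cores are pairwise non-adjacent, and the anchors have $r+8=k+1$ different views. The only vertex of $H$ with $\col D$ in its view is $\delta_{\col D}$.

\medskip\noindent\textbf{The graph $G$.}
Take $16rk+1$ disjoint graphs $H_1,H_2,\dots$ isomorphic to $H$, called \emph{layers}. For $i<j$, join $x\in H_i$ to $y\in H_j$ precisely if $\kappa(x)\in\pi(y)$. The resulting graph $G$ can be constructed in polynomial time.

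\section{From packings to derivations}\label{sec-up}

In this section we prove the first direction of the reduction.

\begin{proposition}\label{pr-up}
If the packing instance is solvable, then $\cw(G)\le k$.
\end{proposition}

\begin{proof}
Order the items so that the groups of a solution are consecutive. List the bundles $I_{s,h}$ with $h\ge1$ item by item, and by increasing $h$ within an item. The list has $n$ entries, and the $j$th entry is the last one of its item whenever $L$ divides $j$.

We add the vertices of $G$ in steps, one layer after another. Each step after the first is a node of the derivation. One child of this node is the preceding step, whose cluster consists of the \emph{old} vertices. The other child is the root of a subtree on the \emph{new} vertices. The first step consists of this subtree alone. At each step we name at most seven \emph{spare} blocks, and group all other old and new vertices into at most $r$ \emph{colour blocks} according to their colour.

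We first describe the steps for a layer as if it contained $\Gamma$ in place of $\Gamma^*$. Begin by adding $R_0$, with its seven vertices as singleton spare blocks. Then do the following for $j=1,\dots,n$, where $I_{s,h}$ is the $j$th entry of the list and $i$ ranges over $\{1,2\}$.
\begin{itemize}
\item[(a)] If $h=1$, add $I_{s,0}$. The spare blocks are the singletons of its five vertices and of $c_{j-1}^1,c_{j-1}^2$.
\item[(b)] Add $T_j\cup I_{s,h}$. The spare blocks are
\[
\{e_{s,h-1}\},\quad\{e_{s,h}\},\quad\{y_j\},\quad\{c_{j-1}^i,g_{s,h}^i\},\quad\{b_j^i,f_{s,h}^i\}.
\]
\item[(c)] Add $R_j$. The spare blocks are $\{y_j\}$, the two sets $\{b_j^i,f_{s,h}^i,w_j^i\}$, the singletons of the pads of $R_j$, the singletons $\{c_j^i\}$ if $j<n$, and $\{e_{s,h}\}$ if $h<\ell_s$. The vertices $z_j^i$ go directly into their colour blocks.
\end{itemize}
Step (c) has at most seven spare blocks, because $h=\ell_s$ whenever $R_j$ has more than one pad. Finally, add the anchors in order, each as the only spare block of its step. Blocks are never split from one step to the next, so (D1) holds along the steps.

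We next check (D2). By (W1)--(W4) and the definitions of $H$ and $G$, no old vertex in a colour block waits for a new vertex. So a new vertex is adjacent to all or none of the old vertices in each colour block. This proves (D2) for any two blocks each of which is a spare singleton or a colour block without new vertices. All other blocks occur in steps (b) and (c) and have colour $\col K_i$ or $\col C_i$. In these steps, an edge between an old and a new vertex that has one end of such a colour has its other end of colour $\col Y$. There are two blocks of colour $\col Y$ to consider.

The first is the colour block. It consists of $y_1,\dots,y_{j-1}$ and vertices of earlier layers. It is complete to every spare block of colour $\col K_i$ or $\col C_i$, and it contains no neighbour of $z_j^i$. So (D2) holds for this block.

The second is $\{y_j\}$. In step (b), the vertex $y_j$ is new and has no old neighbour in a spare block, since it is not adjacent to $c_{j-1}^i$. In step (c), it is old and is not adjacent to $w_j^i$. It is adjacent to $z_j^i$, but it is also adjacent to the whole colour block of $z_j^i$, since that block contains neither $b_j^i$ nor $w_j^i$, and no $z_m^i$ with $m>j$. This proves (D2).

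Now pass to $\Gamma^*$. Put all copies of a vertex in the block of that vertex, and put the glue vertices in the colour block for $\col G$. A glue vertex is added in the same step as its neighbours in $\Gamma^*$, so (D2) still holds at every step.

It remains to give the subtree for each step that adds bundles. Such a step adds at most $8$ vertices of $\Gamma$, and hence at most $120$ copies. Add these one at a time, keeping them as singleton blocks. Then add the glue vertices one at a time, with the latest as a singleton and all earlier ones in a common block. This satisfies (D1) and (D2), uses at most $122\le k$ blocks, and ends with a partition that refines the one prescribed for the step. Lemma~\ref{lm-der} completes the proof.
\end{proof}

\section{From derivations to packings}\label{sec-low}

Until the final theorem of this section, we fix a $k$-derivation of $G$ and work towards a solution of the packing instance. We first locate a layer that is added after one layer is finished and before another is begun. A set \emph{splits} a layer if it contains some, but not all, of its vertices.

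\begin{lemma}\label{lm-split}
Let $S$ be a cluster.
\begin{itemize}
\item[(i)] $S$ splits at most $4rk$ layers.
\item[(ii)] If $S$ contains $H_j$, then $S$ meets $H_i$ for every $i<j$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The pairs $\{x,\delta_{\kappa(x)}\}$ with $x\ne\delta_{\col D}$ form a connected graph on the vertices of a layer. So in each split layer, $S$ contains exactly one member of some such pair. Suppose that more than $4rk$ layers are split. Then we can choose $2k+1$ layers $H_i$ with such pairs $\{x_i,\delta^i\}$, so that all $x_i$ have the same colour and either all or none of them lie in $S$. For distinct chosen indices, $x_i$ is adjacent to $\delta^j$ precisely if $i<j$. Hence, if $i<j<l$ are chosen indices, then $\delta^j$ is adjacent to exactly one of $x_i,x_l$, and $x_j$ is adjacent to exactly one of $\delta^i,\delta^l$. Taking every second chosen layer, we obtain $k+1$ vertices of $S$ with different neighbourhoods outside $S$. This contradicts (D3).

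(ii) The anchors of $H_j$ have $k+1$ different neighbourhoods among the cores of $H_i$. By (D3), these cores cannot all lie outside $S$.
\end{proof}

\begin{lemma}\label{lm-spine}
There are indices $i<j<l$ and nodes $v_0,\dots,v_m$, each a child of the next, such that $C(v_0)$ contains $H_i$ and avoids $H_j$, and $C(v_m)$ contains $H_j$ and avoids $H_l$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm-split}(ii), two disjoint clusters cannot both contain a layer. So the nodes whose clusters contain a layer form a path $u_1,u_2,\dots$ ending at the root. Let $u_0$ be a child of $u_1$. Put $D_0=C(u_0)$ and $D_t=C(u_t)-C(u_{t-1})$ for $t\geq1$. The sets $D_t$ are clusters, they partition $V(G)$, and none of them contains a layer.

Assign to each layer the smallest interval of integers that contains all $t$ for which the layer meets $D_t$. If this interval contains $t$, then the layer is split by $D_t$ or by $C(u_t)$. So each $t$ lies in at most $8rk$ intervals. Repeatedly select an interval with the least right endpoint, and discard all intervals containing that endpoint. As there are $16rk+1$ layers, we select at least three pairwise disjoint intervals. By Lemma~\ref{lm-split}(ii), their order agrees with the order of their layers. If the middle one is $[a,b]$, then $u_{a-1},\dots,u_b$ are the required nodes.
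\end{proof}

Fix these nodes and layers. From now on, $\Gamma^*$ means the graph $\Gamma^*$ inside the middle layer, and the cores are those of the first of the three layers. For $x\in\Gamma^*$, let $\tau(x)\ge1$ be the least $t$ with $x\in C(v_t)$. At \emph{step} $t\in[m]$, we call $x$ \emph{old}, \emph{new} or \emph{future} according as $\tau(x)<t$, $\tau(x)=t$ or $\tau(x)>t$. Old and new vertices are \emph{present}, and the cores are always old. The blocks at step $t$ are those of $\mathcal P_{v_t}$. A block is \emph{spare} if it meets $\Gamma^*$ and contains no core. Note that (D2) applies to each edge between an old and a new vertex, and (D3) applies to each future vertex.

\begin{lemma}\label{lm-rules}
The following hold at every step.
\begin{itemize}
\item[(S1)] The cores and vertices of $\Gamma^*$ in any one block have the same colour. There are at most seven spare blocks.
\item[(S2)] Let $x,y\in\Gamma^*$, and suppose that $x$ waits for $y$. If $x$ is present and $y$ is future, or if $x$ is old and $y$ is new, then $x$ lies in a spare block.
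\item[(S3)] Every new vertex with non-empty view lies in a spare block.
\end{itemize}
\end{lemma}

\begin{proof}
The detectors of the third layer lie outside $C(v_m)$ and distinguish the colours. So the first part of (S1) follows from (D3). In particular, the cores occupy $r=k-7$ blocks.

In (S2), the vertex $y$ is adjacent to exactly one of $x$ and $o_{\kappa(x)}$. These two therefore lie in different blocks, by (D3) in the first case and by (D2) in the second.

A vertex as in (S3) is adjacent to a core. If its own block contained a core, then (D2) would give two adjacent cores, which is impossible.
\end{proof}

The glue vertices allow us to treat each bundle as indivisible.

\begin{lemma}\label{lm-bundle}
For each bundle of $\Gamma$, there is a step at which every vertex of the bundle has a new copy.
\end{lemma}

\begin{proof}
Suppose that at some step the bundle has eight present copies $u_1,\dots,u_8$ and eight future copies $u_1',\dots,u_8'$. Let $a_i$ be the glue vertex of $u_i$ and $u_i'$. If $a_i$ is present, put $(x_i,x_i')=(a_i,u_i')$. Otherwise, put $(x_i,x_i')=(u_i,a_i)$. In both cases $x_i$ waits for the future vertex $x_i'$, and so $x_i$ lies in a spare block. If $x_i$ and $x_j$ have the same colour, where $i\ne j$, then both or neither of them are glue vertices. Hence $x_i'$ is adjacent to $x_i$ and not to $x_j$. By (S1) and (D3) we obtain eight spare blocks, a contradiction.

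Consider the first step at which at least eight copies in the bundle are present. At most seven copies are old and at most seven are future. Since each vertex has $15$ copies, one of them is new.
\end{proof}

Choose such a step for each bundle, and identify each vertex of $\Gamma$ with a copy that is new at the chosen step. Then $\Gamma$ is an induced subgraph of $\Gamma^*$, and $\tau$ is constant on each of its bundles. In the rest of the argument we use only the vertices of $\Gamma$ and the cores.

\begin{lemma}\label{lm-ends}
Every item bundle $I$ satisfies $\tau(R_0)<\tau(I)<\tau(R_n)$.
\end{lemma}

\begin{proof}
At step $\tau(R_0)$, the vertices of $R_0$ occupy seven spare blocks, by (S1) and (S3). If $\tau(I)\le\tau(R_0)$, then the link of $I$ occupies an eighth, by (S3) or by (W4) and (S2). If $\tau(I)\ge\tau(R_n)$, the same rules show that the five vertices of $I$ and the four pads of $R_n$ occupy nine spare blocks at step $\tau(I)$.
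\end{proof}

We say that an item edge $\{e,e'\}$ is \emph{completed} at step $\max\{\tau(e),\tau(e')\}$. At that step its ends lie in two different spare blocks, by (W3) and Lemma~\ref{lm-rules}. The next lemma is the key to the reduction.

\begin{lemma}\label{lm-tick}
Suppose that an item edge is completed at step $t$. Then there is $j\in[n]$ such that
\begin{itemize}
\item[(i)] $R_h$ is present at step $t$ if and only if $h<j$, and
\item[(ii)] $\tau(T_j)=t$.
\end{itemize}
Moreover, no other item edge is completed at step $t$.
\end{lemma}

\begin{proof}
One end of the edge is new. Write $f^1,f^2,g^1,g^2$ for the other vertices in its bundle. These four vertices and the two ends have distinct colours, and they occupy six spare blocks.

Call a vertex of a clock bundle \emph{pending} if it is present and waits for a future vertex of $\Gamma$. A pending vertex lies in a spare block by (S2). It does not share a block with a link, by (S1). Nor does it share a block with $f^i$ or $g^i$, by (S1) and (D3), since these vertices wait for no vertex of $\Gamma$. So all pending vertices lie in one further spare block. In particular, they all have the same colour.

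(i) By Lemma~\ref{lm-ends}, $R_0$ is present and $R_n$ is future. Let $j$ be any index such that $R_{j-1}$ is present and $R_j$ is future. Then $T_j$ is present, as otherwise both $c_{j-1}^1$ and $c_{j-1}^2$ would be pending. Hence $y_j$ is pending, since it waits for $w_j^1$. If $j'$ were another such index, then $y_j$ and $y_{j'}$ would share a block. But the future vertex $w_j^1$ is adjacent to $y_{j'}$ and not to $y_j$, contrary to (D3). So $j$ is unique, and (i) follows. We have also shown that the seventh spare block is that of $y_j$.

(ii) Suppose that $T_j$ is old, and let $i\in\{1,2\}$. The new vertex $f^i$ is adjacent to the old vertex $y_j$, whereas $b_j^i$ is not. By (D2), $b_j^i$ is not in the block of $f^i$. This is the only spare block of colour $\col K_i$, so $b_j^i$ lies in the block of the core $o_{\col K_i}$. By (D1), it remains there.

Now consider the later step $\tau(R_j)$. The new vertex $z_j^i$ is adjacent to the old vertex $y_j$. By (D2) it cannot share a block with $b_j^i$, and so it lies in a spare block. The vertex $w_j^i$ lies in a spare block by (S3). These two blocks differ by (D2), because $o_{\col Y}$ is adjacent to $w_j^i$ and not to $z_j^i$. This gives four spare blocks with colours $\col K_1,\col K_2$. By (S2), $y_j$ lies in a fifth. Finally, $R_j$ has at least three more vertices, namely its pads and, if $j<n$, the vertices $c_j^1,c_j^2$. They have non-empty views and distinct further colours. So there are at least eight spare blocks, a contradiction. Hence $T_j$ is new at step $t$.

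For the last statement, suppose that two distinct item edges $\{x,u\}$ and $\{x',u'\}$ are completed at step $t$. Exactly two spare blocks contain links, so we may assume that $x,x'$ lie in one of them and $u,u'$ in the other. No link is adjacent to two links of the same colour. Hence $x\ne x'$, $u\ne u'$, and $x$ is not adjacent to $u'$. The two blocks are therefore not complete to each other. By (D2), neither edge joins an old vertex to a new one, so all four ends are new.

Since every item path has at least two edges, we may assume that $x$ has a second neighbour $a$ on its path. The link $a$ has the third of the colours $\col E_0,\col E_1,\col E_2$, and no spare block has that colour. So $a$ is not new, by (S3). But $a$ is adjacent to $x$ and not to $x'$. This contradicts (D2) if $a$ is old, and (D3) if $a$ is future.
\end{proof}

We call the number $j$ in Lemma~\ref{lm-tick} the \emph{index} of the item edge. By the lemma, distinct item edges have distinct indices. It remains to show that no item crosses a barrier.

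\begin{lemma}\label{lm-barrier}
For each item, the indices of its edges lie in one of the $q$ intervals $\{(a-1)L+1,\dots,aL\}$, $a\in[q]$.
\end{lemma}

\begin{proof}
Suppose that two edges of one item have indices $j_1\le j<j_2$, where $L$ divides $j$. Then $0<j<n$. Let these edges be completed at steps $t_1$ and $t_2$, and put $t=\tau(R_j)$. Lemma~\ref{lm-tick}(i) gives $t_1<t\le t_2$.

At step $t$, the item path contains an old link and a link that is not old. So some old link has a neighbour on the path that is not old, and it lies in a spare block by (S2). The vertices $w_j^1,w_j^2,c_j^1,c_j^2$ and the two pads of $R_j$ occupy six more spare blocks. We obtain a contradiction by finding an eighth.

If $T_j$ is present, then $y_j$ lies in a spare block by (S2) or (S3), and we are done. So suppose that $T_j$ is future. By Lemma~\ref{lm-ends}, $R_0$ is present. Consider the last present bundle that precedes $T_j$ in the clock order. The bundle after it is future. If this last present bundle is $T_h$, then $y_h$ lies in a spare block by (S2). If it is $R_h$, then $h<j$, and $c_h^1$ lies in a spare block by (S2). This is not the block of $c_j^1$, because the future vertex $y_{h+1}$ is adjacent to $c_j^1$ and not to $c_h^1$. In both cases we have an eighth spare block.
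\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm-main}
For every fixed $k\ge122$, it is NP-complete to decide whether a given graph has clique-width at most $k$.
\end{theorem}

\begin{proof}
A $k$-derivation has polynomial size and can be checked in polynomial time. So the problem is in NP by Lemma~\ref{lm-der}.

Given a packing instance, construct $G$ as in Section~\ref{sec-con}. If the instance is solvable, then $\cw(G)\le k$ by Proposition~\ref{pr-up}. Conversely, suppose that $\cw(G)\le k$, and take a $k$-derivation of $G$. Group the items according to the intervals in Lemma~\ref{lm-barrier}. Item $s$ has $\ell_s$ edges, and all item edges have distinct indices. So each of the $q$ groups has sum at most $L$. As the total is $qL$, each group has sum exactly $L$, and the instance is solvable.
\end{proof}

Since graphs are symbolic maps, the same statement holds for symbolic maps over any fixed set $M$.

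\section{Discussion}\label{sec-disc}

We have shown that bounded clique-width and the exclusion of an induced complete bipartite graph characterize the symbolic maps of networks of bounded treewidth, and that clique-width is hard to determine even at a fixed value. The hardness concerns exact values only. If we allow a gap, then explaining networks can still be found efficiently.

\begin{corollary}\label{cor-alg}
For fixed $k$ and $M$, there are a constant $k'$ and a polynomial-time algorithm that, given $d$, either constructs a network of treewidth at most $k'$ that explains $d$, or correctly reports that no network of treewidth at most $k$ explains $d$.
\end{corollary}

\begin{proof}
Regard $M^\odot$ as a subset of a fixed finite field, and let $\rho(A)$ be the rank of the matrix $(d(x,y))_{x\in A,\,y\notin A}$. The number of classes of $A$ and $\rho(A)$ are bounded in terms of each other. The function $\rho$ is symmetric and submodular, and is at most one on singletons. For such a function and fixed $b$, the algorithm of \cite{OS} runs in polynomial time, and either finds a binary tree on $X$ with $\rho\le3b+1$ on all sides or reports that no such tree has $\rho\le b$ on all sides. By Proposition~\ref{pr-nec}, for suitable $b$ we may reject if it finds no tree, or if $G_d$ has an induced $K_{3k+4,3k+4}$.

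Otherwise we follow the proof of Proposition~\ref{pr-suf}, computing each map $\gamma_C$ one value at a time. Whether a partial map can be extended is a monadic second-order property of a vertex-labelled graph of bounded clique-width. Such properties can be tested in polynomial time \cite{CMR,OS}.
\end{proof}

Several questions remain. We made no effort to reduce the constant $122$, which comes from the number of copies added in one step, and the cases $4\le k\le121$ are not settled here. Our reduction depends on adding several vertices at once, so it does not apply to linear clique-width.

For networks, Theorem~\ref{thm-net} relates the two widths only up to a function. Hence Theorem~\ref{thm-main} does not determine the complexity of deciding whether a map is explained by a network of treewidth at most $k$, for fixed $k\ge2$. It would also be interesting to know how Theorem~\ref{thm-net} changes if least common ancestors are required to be unique when $d$ takes the value $\odot$.

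\end{document}
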